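\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Decay of correlations in the two-dimensional Coulomb gas for $\beta\le 4$}
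\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that for every inverse temperature $0<\beta\le 4$ all bulk
correlation functions of the two-dimensional Coulomb gas factorize at
distance $R$ up to $O(R^{-\beta/4})$, uniformly in the number of particles.
This extends the range in which the gas is known to be a fluid from
$\beta\le2$ to $\beta\le4$. The proof combines a correlation inequality,
obtained from Lorentzian polynomials and valid in any external field, with
the upper bound in the Girvin--MacDonald law, which we establish for all
$\beta>0$.
\end{abstract}

\section{Introduction}

\subsection{Overview}

\subsubsection{}

This paper is about the fluid phase of the two-dimensional Coulomb gas, also
known as the one-component plasma. We show that distant parts of the gas are
asymptotically independent whenever the inverse temperature is at most twice
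its determinantal value. The main tool is an inequality which takes over, in
this range of temperatures, part of the role of the determinantal formulas.

\subsubsection{}

Let $\beta>0$ and $N\ge2$, and let $Q:\C\to\R$ be a continuous function, which
may depend on $N$, such that
\begin{equation}\label{integ}
\int_\C (1+|z|)^{\beta(N-1)}\,e^{-\beta Q(z)}\,d^2z<\infty\,.
\end{equation}
The Coulomb gas is the probability measure on $\C^N$ with density $\Psi^2$,
where
\begin{equation}\label{gas}
\Psi(z_1,\dots,z_N)=\mathrm{const}\cdot
\prod_{i<j}|z_i-z_j|^{\beta/2}\,\prod_i e^{-\beta Q(z_i)/2}\,.
\end{equation}
For a set $X\subset\C$ of $k\le N$ points, the correlation function is
$$
\rho(X)=\frac{N!}{(N-k)!}\int_{\C^{N-k}}\Psi(X,Z)^2\,dZ\,,
$$
and $\rho(X)=0$ if $k>N$. We work on the microscopic scale. For instance,
the potential $Q=|z|^2/2$ produces a droplet of radius $\sqrt N$ and density
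$1/\pi$.

Simulations indicate that the gas is a fluid up to $\beta\approx140$, see
\cite{CLWH} and the survey \cite{Lew}. The basic property of a fluid is
\emph{clustering}:
\begin{equation}\label{clust}
\rho(X\cup Y)-\rho(X)\,\rho(Y)\to0\,,\quad \dist(X,Y)\to\infty\,,
\end{equation}
uniformly in $N$, for sets $X$ and $Y$ of any fixed size in the bulk. This
rules out both positional and orientational order. The problem is to prove
\eqref{clust} for as large a range of $\beta$ as possible.

\subsubsection{}

For $\beta=2$ the correlation functions are determinants, and for quadratic
$Q$ the property \eqref{clust} is classical \cite{Gin,Jan}. Recently, Boursier
and Lebl\'e \cite{BL} proved exponential decay of correlations in the
one-component plasma for $0<\beta\le2$, using the Helffer--Sj\"ostrand
equation. This is the result closest to ours.

For $\beta>2$ one has local laws \cite{AS}, overcrowding estimates \cite{Th},
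hyperuniformity \cite{L1}, and the number rigidity and translation invariance
of the limit points \cite{L2}. These theorems hold at all temperatures, so
they do not tell a fluid from a solid. For even integers $\beta$, the density
$\Psi^2$ comes from a Laughlin state. Clustering is then known on cylinders in
the thin regime, see \cite{JLS,SW}, and for $\beta=6$ the spectral gap of the
parent Hamiltonian on the sphere was obtained in \cite{OAI}. To our knowledge,
\eqref{clust} has been open for every $2<\beta<4$.

\subsubsection{}

We prove \eqref{clust} for all $0<\beta\le4$, with the rate
$\dist(X,Y)^{-\beta/4}$, see Theorem \ref{t1}. The result covers general smooth
potentials in the plane and the gas on the sphere. With a smaller exponent, it
also covers backgrounds that vary on the microscopic scale.

For a uniform background the true decay is expected to be exponential. We do
not prove this, and for $\beta\le2$ our rate is weaker than that of
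\cite{BL}. Nor do we prove that the $N\to\infty$ limit is unique: our estimates
hold for finite $N$ and pass to every limit point.

\subsubsection{}

Recall how clustering arises for $\beta=2$. Each particle splits into a
holomorphic and an antiholomorphic half. The correlators of these halves are
the minors of a single kernel $K$, by Wick's theorem or, in the language of
$\tau$-functions, by the higher Fay identities \cite{ASV}. Hence
\eqref{clust} follows from the decay of $K$.

For general $\beta$ we split each particle into two halves by writing the
density as $\Psi\cdot\Psi$. The determinantal identities are lost. For
$\beta\le4$, however, the correlators of the halves are the coefficients of a
Lorentzian polynomial in the sense of Br\"and\'en and Huh \cite{BH}. The
resulting inequalities are enough to reduce \eqref{clust} to the decay of one
kernel, and this kernel decays by an argument of Mermin--Wagner type.

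\subsection{Bounds for the correlation functions}

\subsubsection{The background}\label{sback}

Write $U^\sigma(z)=\int\log|z-w|\,d\sigma(w)$ for the potential of a measure
$\sigma$, and $D(x,R)$ for the open disc with center $x$ and radius $R$. Fix
$\kappa\ge1$. In addition to \eqref{integ}, we assume the following.
\begin{itemize}
\item[(A)] $Q\in C^2(\C)$ and $\Delta Q\le\kappa$.
\item[(B)] There is a positive measure $\sigma$ with density at most $\kappa$,
with $\int\log(1+|z|)\,d\sigma<\infty$ and $|\sigma(\C)-N|\le\kappa$, and there
is a constant $c_Q$, such that $U^\sigma+c_Q\le Q$ on $\C$, with equality on
the support $\Sigma$ of $\sigma$.
\end{itemize}
We use the same letter for $\sigma$ and its density. In the interior of
$\Sigma$ we have $\sigma=\Delta Q/2\pi$.

\begin{definition}
A \emph{bulk disc} is a disc contained in $\Sigma$ on which
$\sigma\ge1/\kappa$ and $|\nabla^2Q|\le\kappa$. A bulk disc of radius $R$ is
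\emph{smooth} if $\nabla^2Q$ is Lipschitz on it with constant $\kappa/R$.
\end{definition}

Both properties pass to smaller discs. In each of the following examples,
$\kappa$ can be chosen independently of $N$.
\begin{itemize}
\item If $Q=|z|^2/2$, then every disc contained in $D(0,\sqrt N)$ is smooth.
\item Let $Q(z)=NV(z/\sqrt N)$, where $V\in C^3$, $\Delta V$ is bounded above,
and $V(z)/\log|z|\to\infty$ as $z\to\infty$. Then $\sigma$ is the rescaled
equilibrium measure of $V$, see \cite{HM}. If $\mathcal K$ is a compact subset
of the interior of the droplet of $V$ on which $\Delta V>0$, then every disc
contained in $\sqrt N\,\mathcal K$ is smooth.
\item In stereographic coordinates, the gas on the round sphere has
$Q=\frac{N'}2\log(1+|z|^2/N')$, where $N'=N-1+4/\beta$. Here
$\sigma=\pi^{-1}(1+|z|^2/N')^{-2}$, and every disc contained in
$D(0,2\sqrt{N'})$ is smooth.
\item Add to $|z|^2/2$ a small smooth periodic function, cut off smoothly
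inside the droplet. Then every disc contained in $D(0,\sqrt N)$ is a bulk disc.
\end{itemize}

\subsubsection{Main result}

Unless stated otherwise, the positive constants $c,C,R_0,\eta$ and those
implied by $O(\cdot)$ depend only on $\beta$ and $\kappa$.

\begin{theorem}\label{t1}
Let $0<\beta\le4$ and $R\ge R_0$. Let $X,Y\subset\C$ be finite sets with $k$
points in total, each of which is the center of a smooth disc of radius $R$.
If $\dist(X,Y)\ge R$, then
\begin{equation}\label{main}
\big|\rho(X\cup Y)-\rho(X)\,\rho(Y)\big|\le e^{Ck^2}\,R^{-\beta/4}\,.
\end{equation}
For bulk discs in place of smooth ones, the same holds with $\beta/4$ replaced
by some $\eta>0$.
\end{theorem}

With an arbitrarily small loss in the exponent, the estimate extends to all
bounded local observables.

\begin{theorem}\label{t2}
Let $0<\beta\le4$ and $a,\delta>0$. Let $x$ and $y$ be centers of smooth discs
of radius $R\ge1$, with $|x-y|\ge R$. If $F$ and $G$ are bounded measurable
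functions of the configurations of particles in $D(x,a)$ and $D(y,a)$,
respectively, then
\begin{equation}\label{mix}
|\Cov(F,G)|\le C(\beta,\kappa,a,\delta)\,\|F\|_\infty\|G\|_\infty\,
R^{-\beta/4+\delta}\,.
\end{equation}
For bulk discs, the same holds with $\beta/4$ replaced by $\eta$.
\end{theorem}

In particular, every infinite-volume limit of the gas on the sphere is an
isotropic, stationary, and mixing point process, see Section \ref{slim}. For
comparison, the theory of two-dimensional melting \cite{NH} predicts that
orientational correlations do not decay in a solid and decay no faster than
$R^{-1/4}$ in a hexatic. For $2<\beta\le4$, both are excluded by \eqref{mix}.

\subsubsection{The function $\gamma$}

For two sets $A,B\subset\C$ of the same size $k\le N$, put
\begin{equation}\label{defW}
W(A;B)=\frac{N!}{(N-k)!}\int_{\C^{N-k}}\Psi(A,Z)\,\Psi(B,Z)\,dZ\,,
\end{equation}
and put $W(A;B)=0$ if $k>N$. The integrals converge by \eqref{integ}. We have
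$W(A;A)=\rho(A)$ and $W(\emptyset;\emptyset)=1$. The kernel mentioned above is
$$
\gamma(x,y)=\frac{W(x;y)}{\sqrt{\rho(x)\rho(y)}}\in(0,1]\,.
$$
It is the normalized one-body density matrix of the positive wave function
$\Psi$. Theorem \ref{t1} rests on the following two statements. The first does
not use the assumptions (A) and (B).

\begin{theorem}\label{t3}
Let $0<\beta\le4$ and let $Q$ be any continuous function satisfying
\eqref{integ}. For disjoint nonempty sets $X,Y\subset\C$ with $k$ points in
total,
$$
\big|\rho(X\cup Y)-\rho(X)\,\rho(Y)\big|\le
e^{Ck^2}\,\max_{x\in X,\,y\in Y}\gamma(x,y)\prod_{u\in X\cup Y}\rho(u)\,,
$$
where $C$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{t4}
Let $\beta>0$ be arbitrary. If $x$ and $y$ are centers of smooth discs of
radius $R\ge1$ and $|x-y|\ge R$, then
$$
\gamma(x,y)\le C\,R^{-\beta/4}\,.
$$
For bulk discs, the same holds with $\beta/4$ replaced by some $\eta>0$.
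\end{theorem}

For $\beta=2m$, the exponent $m/2$ is the one predicted by Girvin and
MacDonald \cite{GM} for the modulus of the Laughlin wave function.

\section{Proof of the correlation inequality}

\subsection{}

In this section $0<\beta\le4$. We begin with the facts we need from
\cite{BH}. A homogeneous polynomial of degree $d$ with nonnegative coefficients
is \emph{Lorentzian} if its support is M-convex and each of its partial
derivatives of order $d-2$ is a quadratic form with at most one positive
eigenvalue \cite[Theorem 2.25]{BH}. The only support that we have to check
directly is the set of all square-free monomials of a given degree, which is
M-convex.

The class of Lorentzian polynomials is closed under
\begin{itemize}
\item limits and multiplication by nonnegative constants;
\item linear substitutions with nonnegative coefficients, including rescaling
variables and setting them to zero \cite[Theorem 2.10]{BH};
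\item derivatives in nonnegative directions \cite[Corollary 2.11]{BH};
\item products \cite[Corollary 2.32]{BH}.
\end{itemize}
Finally, a nonzero Lorentzian polynomial is log-concave on the positive orthant
\cite[Theorem 2.30]{BH}.

\subsection{}

For a finite set $S\subset\C$, let
$$
V(S)=\prod_{\{u,v\}\subset S}|u-v|^{\beta/2}\,,
$$
the product being over unordered pairs of distinct points. Fix a finite set
$\Omega\subset\C$ and variables $\xi_u$, $u\in\Omega$. Write
$\xi^S=\prod_{u\in S}\xi_u$ and, for $0\le d\le|\Omega|$, consider
$$
f_d(\xi)=\sum_{S\subset\Omega,\,|S|=d}V(S)\,\xi^S\,,\qquad
f_d^*(\xi)=\sum_{S\subset\Omega,\,|S|=d}V(S)\,\xi^{\Omega\setminus S}\,.
$$
The assertion about $f_d$ in the next lemma is a special case of a result of
\cite{ALOV} on powers of determinants. We include the short proof.

\begin{lemma}\label{lvand}
The polynomials $f_d$ and $f_d^*$ are Lorentzian.
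\end{lemma}

\begin{proof}
For $f_d$ we may assume $d\ge2$. Differentiate $f_d$ in the variables indexed
by a set $T$ of size $d-2$. The Hessian of the result is
$$
\Big[V(T)\,c_u\,c_v\,|u-v|^{\beta/2}\Big]_{u,v\in\Omega\setminus T}\,,\qquad
c_u=\prod_{w\in T}|u-w|^{\beta/2}\,.
$$
Since $\beta/2\le2$, Schoenberg's theorem \cite{Sch} gives
$\sum a_ua_v|u-v|^{\beta/2}\le0$ for all real $a_u$ with $\sum a_u=0$. Thus the
Hessian is nonpositive on a hyperplane and has at most one positive
eigenvalue. The other derivatives of order $d-2$ vanish, so $f_d$ is
Lorentzian.

Now put $p_u=\prod_{v\in\Omega\setminus u}|u-v|^{\beta/2}$. Counting the pairs
inside $T$, outside $T$, and across, we find for every $T\subset\Omega$ that
$$
V(\Omega\setminus T)=V(\Omega)\,V(T)\prod_{u\in T}p_u^{-1}\,.
$$
Therefore $f_d^*(\xi)=V(\Omega)\,f_{|\Omega|-d}\big((\xi_u/p_u)_u\big)$ is
Lorentzian as well.
\end{proof}

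\subsection{}

We now contract $f_N$ with $f_N^*$. Contractions of this kind are familiar for
stable polynomials, see for example \cite{AO}, and related constructions for
Lorentzian polynomials appear in \cite{RSW,RU}.

Fix a finite set $E\subset\C$. Let $\Omega=E\sqcup\Gamma$, where $\Gamma$ is a
set of at least $N$ points carrying weights $m_u>0$. Take variables $s_u,t_u$
for $u\in E$ and $\zeta_u$ for $u\in\Gamma$. By Lemma \ref{lvand}, the product
$$
f_N\big(s,(m_u\zeta_u)_u\big)\,f_N^*(t,\zeta)
$$
is Lorentzian. So is its coefficient of $\zeta^\Gamma$, which is obtained by
differentiating once in each $\zeta_u$ and setting $\zeta=0$. Since
$\zeta^Z\zeta^{\Gamma\setminus Z'}=\zeta^\Gamma$ only for $Z=Z'$, this
coefficient equals
\begin{equation}\label{contr}
\sum_{\substack{A,B\subset E\\|A|=|B|\le N}}s^A\,t^{E\setminus B}
\sum_{\substack{Z\subset\Gamma\\|Z|=N-|A|}}V(A\cup Z)\,V(B\cup Z)\,m^Z\,.
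\end{equation}

Regarded as a function of a tuple of points, $V$ is continuous and vanishes
when two points coincide. Hence the inner sum in \eqref{contr} is $1/(N-|A|)!$
times the integral of a continuous function against a power of the measure
$\sum m_u\delta_u$. Let this measure, supported in a fixed disc, converge
weakly to the restriction of $e^{-\beta Q}d^2z$ to that disc. Then let the disc
exhaust $\C$ and use monotone convergence. The limit is Lorentzian, and its
coefficients differ from \eqref{defW} by a common constant and by the factors
$e^{-\beta Q/2}$ at the points of $A$ and of $B$. These factors are absorbed by
rescaling $s$, $t$, and the polynomial itself. We have proved the following.

\begin{proposition}\label{plor}
For every finite $E\subset\C$, the polynomial
$$
\sum_{A,B\subset E,\ |A|=|B|}W(A;B)\,s^A\,t^{E\setminus B}
$$
is Lorentzian of degree $|E|$.
\end{proposition}

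After one more rescaling, the same is true of
$$
P(s,t)=\sum w(A;B)\,s^A\,t^{E\setminus B}\,,\qquad
w(A;B)=\frac{W(A;B)}{\prod_{a\in A}\rho(a)^{1/2}\prod_{b\in B}\rho(b)^{1/2}}\,.
$$
Note that $w(\emptyset;\emptyset)=1$ and $w(a;b)=\gamma(a,b)\le1$.

\subsection{}

Let $E=X\sqcup Y$, with $|X|=n$, $|Y|=m$, and $k=n+m$. Put
$$
\e=\max_{x\in X,\,y\in Y}\gamma(x,y)\,.
$$
Decompose $P=\sum_qP_q$, where $P_q$ collects the terms with
$|A\cap X|-|B\cap X|=q$. Thus $P_q$ has degree $n+q$ in the $2n$ variables
indexed by $X$ and degree $m-q$ in the $2m$ variables indexed by $Y$. Rescaling
the first group of variables shows that $\sum\lambda^qP_q$ is Lorentzian for
every $\lambda>0$.

Take $\lambda\in\{\e,1,\e^{-1}\}$, and let $\one$ denote a vector of ones. The
function
$$
g(\tau)=\sum_q\lambda^q\,P_q(\tau\one,\one)\,,\quad \tau\ge0\,,
$$
is log-concave, and $g(0)=1$. Its derivative $g'(0)$ is a sum of $k^2$ terms
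$\lambda^q\gamma(a,b)$. Here $q=0$ unless one of the points $a,b$ lies in $X$
and the other in $Y$, in which case $q=\pm1$ and $\gamma(a,b)\le\e$. So each
term is at most $1$, and $g(1)\le e^{g'(0)}\le e^{k^2}$. Since all coefficients
are nonnegative, this gives
\begin{equation}\label{Pq}
P_q(\one,\one)\le e^{k^2}\,\e^{|q|}\,.
\end{equation}
The argument with $\lambda=1$ does not involve the splitting of $E$. It shows
that, for any set $E$ of $k$ points,
\begin{equation}\label{upper}
\rho(E)\le e^{k^2}\prod_{u\in E}\rho(u)\,.
\end{equation}

\subsection{}

It remains to show that $P_0$ is close to a product. Let $u_1,\dots,u_n$ be
directions in the space $\R^{2n}$ of the variables indexed by $X$, and let
$v_1,\dots,v_m$ be directions in the space $\R^{2m}$ of those indexed by $Y$.
The number
$$
T(\bu;\bv)=\partial_{u_1}\cdots\partial_{u_n}\,
\partial_{v_1}\cdots\partial_{v_m}P
$$
is multilinear in the directions and involves only $P_0$. Call a direction in
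$\R^{2n}$ or $\R^{2m}$ \emph{admissible} if all its coordinates lie in $[1,2]$.
We have $T(\one;\one)=n!\,m!\,P_0(\one,\one)$ and $P_0(\one,\one)\ge1$. So for
admissible directions, by \eqref{Pq},
\begin{equation}\label{Tb}
1\le T(\bu;\bv)\le M\,,\qquad M=2^k\,k!\,e^{k^2}\,.
\end{equation}

Differentiate $P$ in $n-1$ admissible directions of the first kind and $m-1$ of
the second. The result is a Lorentzian quadratic form. Denote by $H$ its
Hessian, a bilinear form on $\R^{2n}\oplus\R^{2m}$. Let $u,u'\in\R^{2n}$ and
$v,v'\in\R^{2m}$ be admissible. The values of $H$ on pairs from $\{u,u'\}$
involve only $P_1$, and those on pairs from $\{v,v'\}$ involve only $P_{-1}$.
By \eqref{Pq}, all these values lie in $[0,M\e]$. Hence the Gram matrix of
$u,u',v,v'$ differs from
$$
\begin{bmatrix}0&\mathcal B\\ \mathcal B^{t}&0\end{bmatrix}\,,\qquad
\mathcal B=\begin{bmatrix}H(u,v)&H(u,v')\\H(u',v)&H(u',v')\end{bmatrix}\,,
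$$
by a symmetric matrix of norm at most $2M\e$. The two largest eigenvalues of
the displayed $4\times4$ matrix are the singular values of $\mathcal B$,
whereas the Gram matrix has at most one positive eigenvalue. By Weyl's
inequality, the smaller singular value of $\mathcal B$ is at most $2M\e$. The
larger one is at most $2M$, so $|\det\mathcal B|\le4M^2\e$. As the entries of
$\mathcal B$ are at least $1$,
$$
\left|\log\frac{H(u,v)\,H(u',v')}{H(u,v')\,H(u',v)}\right|\le4M^2\e\,.
$$

This bounds the mixed second difference of $\log T$ with respect to one $u_i$
and one $v_j$. Pass from $\bu$ to $\bu'$ and from $\bv$ to $\bv'$ one direction
at a time and add the $nm\le k^2/4$ mixed differences. Using \eqref{Tb} to
remove the logarithm, we obtain
\begin{equation}\label{minor}
\big|T(\bu;\bv)\,T(\bu';\bv')-T(\bu;\bv')\,T(\bu';\bv)\big|\le k^2M^4\e
\end{equation}
for all admissible directions.

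The expression inside the absolute value is multilinear in $2k$ directions, and
every coordinate vector is a difference of two admissible ones. So
\eqref{minor} holds for coordinate vectors with an additional factor $4^k$.
Choose for $\bu,\bu',\bv,\bv'$ the coordinate directions of
$$
(s_x)_{x\in X}\,,\quad(t_x)_{x\in X}\,,\quad(s_y)_{y\in Y}\,,\quad
(t_y)_{y\in Y}\,,
$$
respectively. The four values of $T$ are then coefficients of $P$, and we get
$$
\big|w(E;E)\,w(\emptyset;\emptyset)-w(X;X)\,w(Y;Y)\big|\le4^k\,k^2M^4\e\,.
$$
This is the assertion of Theorem \ref{t3}.

\subsection{Examples and remarks}

\subsubsection{}

For $E=\{x,y\}$ the constant can be made sharp. Let
$g=\rho(\{x,y\})/\rho(x)\rho(y)$ be the pair correlation. Then
$$
P=t_xt_y+s_xt_y+s_yt_x+\gamma\,(s_xt_x+s_yt_y)+g\,s_xs_y\,,
$$
and the determinant of its Hessian is
$$
\big(g-(1+\gamma)^2\big)\big(g-(1-\gamma)^2\big)\,.
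$$
A symmetric $4\times4$ matrix with exactly one positive eigenvalue has
nonpositive determinant. Therefore
\begin{equation}\label{tri}
\big|\sqrt{g(x,y)}-1\big|\le\gamma(x,y)\,.
\end{equation}
This triangle inequality replaces the three-term identity
$\rho(\{x,y\})=\rho(x)\rho(y)-|K(x,y)|^2$ of the determinantal case. See
\cite{BHKL} for triangle inequalities in the general theory of Lorentzian
polynomials.

\subsubsection{}

The inequality \eqref{tri} fails for every $\beta>4$. Take $N=2$, let
$e^{-\beta Q}d^2z$ concentrate equally at the points $\pm1$, and put $x=i$,
$y=-i$. In the limit, $\gamma=1$ and $g=2^{\beta-2}$, so that \eqref{tri}
becomes $\beta\le4$. Thus $\beta=4$ is the exact limit of this inequality,
although no phase transition is expected there.

\section{Decay of correlations}

\subsection{Strategy}

\subsubsection{}

Until Section \ref{sfinal}, $\beta>0$ is arbitrary. For $t\in[0,1]$, let
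$\PP_t$ be the law of $N-1$ particles in the presence of the fixed charges
$\omega=(1-t)\delta_x+t\delta_y$. Its density is
\begin{equation}\label{Pt}
e^{-\phi(t)}\prod_{i<j}|z_i-z_j|^\beta\,
\prod_i e^{\beta U^\omega(z_i)-\beta Q(z_i)}\,,
\end{equation}
where $e^{\phi(t)}$ is the normalizing constant. The function $\phi$ is
continuous on $[0,1]$ and smooth on $(0,1)$. From the definitions,
$$
\log\gamma(x,y)=\phi(\tfrac12)-\tfrac12\big(\phi(0)+\phi(1)\big)\,,\qquad
\phi''(t)=\Var_t\Lambda\,,
$$
where
$$
\Lambda=\beta\sum_i\big(\log|z_i-y|-\log|z_i-x|\big)\,.
$$
Consequently,
\begin{equation}\label{conv}
\log\gamma(x,y)\le-\tfrac18\inf_{0<t<1}\Var_t\Lambda\,.
\end{equation}

\subsubsection{}

We thus need a lower bound on the fluctuations of the potential difference
between $x$ and $y$. As in Mermin's argument \cite{M}, we obtain it by moving
the particles along a vector field. To evaluate the cost of this motion we need
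a weak local law under the measures $\PP_t$. Much finer local laws are known
for the gas without fixed charges \cite{AS}. We give a direct proof of the
version required here, so that the constants are visibly uniform in $x$, $y$,
and $t$.

\subsection{A local law}

\subsubsection{}

In this subsection, the particles are distributed either according to one of
the measures $\PP_t$ or according to $\Psi^2$. In the latter case we put
$\omega=0$ and $y=x$. Let $\mu=\sum\delta_{z_i}$, so that $\mu+\omega$ has mass
$N$ in both cases. We place the origin at $x$.

\begin{proposition}\label{plocal}
Suppose that $x=0$ and $y$ are centers of bulk discs of radius $R_0$, where
$R_0=R_0(\beta,\kappa)$ is large enough. There is a random variable $S\ge1$
with $\E\,e^S\le C$ such that almost surely the following holds.
\begin{itemize}
\item[(i)] For all $L\ge1$, we have $\mu(D(0,L))\le CSL^2$.
\item[(ii)] For all $1\le p<p'\le\infty$, all $w$ with $|w|\le p$, and all
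$C^1$ functions $f$ on the annulus $p<|z|<p'$ satisfying
$$
|f(z)|\le\frac1{|z|^2}\,,\qquad|\nabla f(z)|\le\frac1{|z|^2\,|z-w|}\,,
$$
we have
$$
\left|\int_{p<|z|<p'}f\,d(\mu-\sigma)\right|\le CS\,p^{-1/4}\,.
$$
\end{itemize}
\end{proposition}

The proof occupies Sections \ref{sl1}--\ref{sl4}.

\subsubsection{}\label{sl1}

Write $\jb u=2+|u|$ and $\ell(u)=\log\jb u$. Put
$$
\Phi=U^{\mu+\omega}-Q\,,\qquad\Phi_i(u)=\Phi(u)-\log|u-z_i|\,.
$$
The function $\Phi_i$ does not depend on $z_i$, and the conditional density of
$z_i$ given the other particles is proportional to $e^{\beta\Phi_i}$. Define
$$
\Xi=\sum_i\jb{z_i}^{-3}\int_\C\jb u^{-3}\,
e^{\beta(\Phi_i(u)-\Phi_i(z_i))}\,d^2u\,,\qquad S=\log(3+\Xi)\,.
$$
Integrating the $i$th term first over $z_i$, we find
\begin{equation}\label{EXi}
\E\,\Xi=\left(\int_\C\jb z^{-3}\,d^2z\right)\E\sum_i\jb{z_i}^{-3}<\infty\,.
\end{equation}
This is a weighted form of an identity used by Ameur \cite{Am}.

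By (A), the function $\Phi_i+\kappa|\cdot-u|^2/4$ is subharmonic for each $u$.
Hence $e^{\beta\Phi_i(u)}\le C\int_{D(u,1)}e^{\beta\Phi_i}$. Combining this
with the definition of $\Xi$ and with $\log|u-z_i|\le\ell(u)+\ell(z_i)$, we get
$$
\Phi(u)\le\Phi_i(z_i)+C_1\big(S+\ell(u)+\ell(z_i)\big)
$$
for all $u$ and $i$. So the number $\Phi_*=\sup(\Phi-C_1\ell)$ is finite, and
\begin{equation}\label{nearmax}
\Phi\le\Phi_*+C_1\ell\,,\qquad
\Phi_i(z_i)\ge\Phi_*-C_1\big(S+\ell(z_i)\big)\,.
\end{equation}

\subsubsection{}\label{sl2}

Consider the function
$$
\Theta=U^{\mu+\omega}-U^\sigma-c_Q-\Phi_*\,.
$$
By (B), we have $\Theta\ge\Phi-\Phi_*$, with equality on $\Sigma$. Moreover,
\begin{equation}\label{lapl}
\Delta\Theta=2\pi(\mu+\omega-\sigma)\,,\qquad
\lim_{u\to\infty}\frac{\Theta(u)}{\log|u|}=N-\sigma(\C)\in[-\kappa,\kappa]\,.
\end{equation}
Let a tilde denote averaging over discs of radius $r_0=\sqrt\kappa$.

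The average of $\Phi$ over $D(z_i,2r_0)$ is at least $\Phi_i(z_i)-C$, again by
(A). By \eqref{nearmax}, the function $\Phi_*+C_1\ell-\Phi$ is nonnegative and
its average over this disc is at most $C(S+\ell(z_i))$. Its average over any
subdisc of radius $r_0$ is at most four times as large. Therefore
\begin{equation}\label{nearpart}
\widetilde\Theta(u)\ge-C_2\big(S+\ell(u)\big)\qquad
\textup{if $|u-z_i|\le r_0$ for some $i$}\,.
\end{equation}

We extend these bounds to the whole plane by the maximum principle. Let
$\lambda$ be the measure with density $1/2\kappa$ on $D(0,R_1)$. Choose
$R_1\ge3$ so that $\lambda(\C)\ge3\max(C_1,C_2,\kappa)$, and require
$R_0\ge R_1+2r_0$. The potential $b=U^\lambda$ is at least
$\lambda(\C)\big(\log\max(|u|,R_1)-\frac12\big)$, whence
$$
\max(C_1,C_2)\,\ell\le b\le C\ell\,.
$$

On $\Sigma$ we have $\Theta-b\le0$, by \eqref{nearmax}. The function $\Theta-b$
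is upper semicontinuous, is subharmonic outside $\Sigma$, and tends to
$-\infty$ at infinity by \eqref{lapl}. Hence $\Theta\le b$ everywhere.

Next, $\widetilde\omega$ has density at most $1/\pi\kappa$, while
$\widetilde\sigma\ge1/\kappa$ on the supports of $\widetilde\omega$ and
$\lambda$. Thus $\widetilde\omega+\lambda\le\widetilde\sigma$, and the
continuous function $\widetilde\Theta+b$ is superharmonic outside the discs
$|u-z_i|\le r_0$. It tends to $+\infty$ at infinity, and on these discs it is
at least $-C_2S$ by \eqref{nearpart}. Hence $\widetilde\Theta+b\ge-C_2S$
everywhere.

The upper bound on $\Theta$ and the lower bound on its averages together give
\begin{equation}\label{L1}
\int_{D(u,r_0)}|\Theta|\le C\big(S+\ell(u)\big)\,,\quad u\in\C\,.
\end{equation}

\subsubsection{}\label{sl3}

Test the first equation in \eqref{lapl} against a bump function of unit size.
By \eqref{L1}, we get $\mu(D(u,1))\le C(S+\ell(u))$ for all $u$, and therefore
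$\sum\jb{z_i}^{-3}\le CS$. Now \eqref{EXi} and Jensen's inequality yield
$$
\E\,e^S\le3+C\,\E S\le3+C\log\E\,e^S\,.
$$
Since $\E\,e^S$ is finite, it is bounded by a constant.

\subsubsection{}\label{sl4}

Let $L\ge1$ and tile the plane by half-open squares $\square$ of side
$L^{3/4}$. We consider only the $O(L^{1/2})$ squares that meet $D(0,2L)$. The
indicator of such a square lies between two smooth functions with values in
$[0,1]$ which agree with it outside the $L^{1/2}$-neighborhood of
$\partial\square$ and have Laplacian $O(1/L)$. By \eqref{lapl} and \eqref{L1},
$$
|(\mu-\sigma)(\square)|\le CL^{5/4}+CL^{1/2}(S+\log L)+1\le CSL^{5/4}\,.
$$
In particular, $(\mu+\sigma)(\square)\le CSL^{3/2}$, and summation over the
squares proves (i).

For (ii), cut the annulus into pieces $L\le|z|<2L$, where $L=2^jp$, $j\ge0$.
Let $g$ be equal to $L^2f$ on one piece and to zero elsewhere, so that
$|g|\le1$. The boundary of the piece meets $O(L^{1/4})$ squares. On any other
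square, the oscillation of $g$ is at most
$C\min\big(1,L^{3/4}/\dist(\square,w)\big)$. It follows that
$\sum_\square\osc_\square g\le CL^{1/4}$, and
$$
\left|\int g\,d(\mu-\sigma)\right|\le
\sum_\square\Big(|(\mu-\sigma)(\square)|+
(\mu+\sigma)(\square)\,\osc_\square g\Big)\le CSL^{7/4}\,.
$$
The piece thus contributes at most $CSL^{-1/4}$. Summing over $j$ completes
the proof of Proposition \ref{plocal}.

\subsection{Fluctuations of the potential}

\subsubsection{}

We now prove Theorem \ref{t4}. Since $\gamma\le1$, we may assume that $R$ is
large. Let $v:\C\to\C$ be a smooth compactly supported vector field which
vanishes near $x$ and $y$. For small $\tau$, make the change of variables
$z_i\mapsto z_i+\tau v(z_i)$. It multiplies the measure \eqref{Pt} by a factor
$e^{\theta(\tau)}$, Jacobian included. The quotients $(v(z)-v(w))/(z-w)$ are
bounded, so for fixed $N$ the function $\theta$ and its first two derivatives
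in $\tau$ are bounded uniformly in the configuration.

We may therefore differentiate, at $\tau=0$, the identities
$$
\E_t\,e^{\theta(\tau)}=1\,,\qquad
\E_t\Big[\Lambda\big((z_i+\tau v(z_i))_i\big)\,e^{\theta(\tau)}\Big]
=\E_t\Lambda\,.
$$
This gives $\E_t\theta'=0$, $\E_t(\theta')^2=-\E_t\theta''$, and
$\E_t\,\partial_v\Lambda=-\Cov_t(\Lambda,\theta')$, where
$\partial_v=\sum v(z_i)\cdot\nabla_i$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CR}
\big(\E_t\,\partial_v\Lambda\big)^2\le\Var_t\Lambda\cdot\E_t(-\theta'')\,.
\end{equation}
Explicitly, with $v_i=v(z_i)$,
\begin{multline}\label{hess}
-\theta''=\beta\sum_{i<j}\Re\left(\frac{v_i-v_j}{z_i-z_j}\right)^2
+\beta\sum_i\nabla^2Q(z_i)(v_i,v_i)\\
+\beta\sum_i\Re\left(\frac{(1-t)\,v_i^2}{(z_i-x)^2}+
\frac{t\,v_i^2}{(z_i-y)^2}\right)+\sum_i\tr\big(\nabla v(z_i)^2\big)\,.
\end{multline}

\subsubsection{}

The field $v$ will be assembled from two radial fields. Put $r=R/4$ and
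$$
\psi(z)=\frac{\chi(|z|)}{\bar z}\,,
$$
where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[2,r/2]$, $\chi=0$ outside
$(1,r)$, and $|\chi'(p)|\le C/p$. Then $|\psi|\le1/|z|$ and
$|\nabla\psi|\le C\jb z^{-2}$. Set
$$
h(z,w)=\frac{\psi(z)-\psi(w)}{z-w}\,.
$$
With the origin at $x$, define
$$
\sA_x=\sum_i\frac{\chi(|z_i|)}{|z_i|^2}\,,\qquad
\sB_x=\sum_{i<j}\Re h(z_i,z_j)^2+
\sum_i\nabla^2Q(z_i)\big(\psi(z_i),\psi(z_i)\big)\,.
$$

\begin{lemma}\label{lAB}
Let $S$ be as in Proposition \ref{plocal}. If $D(x,R)$ is a bulk disc, then
$$
\sA_x\ge c\log R-CS\,,\qquad|\sB_x|\le CS^2\log R\,.
$$
If it is smooth, then
$$
\sA_x=2\pi\sigma(x)\log R+O(S)\,,\qquad
\sB_x=\big(2\pi\sigma(x)\big)^2\log R+O(S^2)\,.
$$
\end{lemma}

\begin{proof}
We first check that the integrals
$$
\alpha(p)=\int_{|z|>p}z^{-2}\,d\sigma(z)\,,\quad1\le p\le r\,,
$$
are bounded. Expanding the logarithm, we find
$$
\frac1{2\pi}\int_0^{2\pi}U^\sigma(pe^{i\vartheta})\,e^{-2i\vartheta}\,d\vartheta
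=-\frac{p^2}4\,\alpha(p)-\frac1{4p^2}\int_{|z|<p}\bar z^2\,d\sigma\,.
$$
The left-hand side is $O(p^2)$ by Taylor's formula, because $U^\sigma=Q-c_Q$
has bounded Hessian on $D(0,R)$. The last term is also $O(p^2)$. So
$\alpha(p)=O(1)$.

By part (ii) of Proposition \ref{plocal}, with $w=0$,
\begin{equation}\label{sums}
\sum_{2<|z_i|<r}\frac1{|z_i|^2}=\int_{2<|z|<r}\frac{d\sigma}{|z|^2}+O(S)\,,
\qquad\sum_{2<|z_i|<r}\frac1{z_i^2}=O(S)\,.
\end{equation}
By part (i), the first sum differs from $\sA_x$ by $O(S)$. The integral lies
between $c\log R$ and $C\log R$. In the smooth case it equals
$2\pi\sigma(0)\log R+O(1)$, because $\sigma(z)=\sigma(0)+O(|z|/R)$. This proves
the claims about $\sA_x$.

We turn to $\sB_x$. For $|z|>|w|\ge1$ we have
\begin{equation}\label{hb}
|h|\le\frac C{|z||w|}\,,\qquad
|\nabla_zh|\le\frac C{|z||w||z-w|}\,,\qquad
\left|h+\frac{\psi(w)}z\right|\le\frac C{|z|^2}\,.
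\end{equation}
The first bound follows from the bound on $\nabla\psi$ if $|z-w|\le|z|/2$, and
from the bound on $\psi$ otherwise. It implies the second. The third follows
from the first if $|z|\le2|w|$, and otherwise from the formula
$$
h+\frac{\psi(w)}z=\frac{z\psi(z)-w\psi(w)}{z(z-w)}\,.
$$
In particular,
$$
\Re h(z,w)^2=\Re\frac{\psi(w)^2}{z^2}+J(z,w)\,,\qquad
|J(z,w)|\le\frac C{|w|\,|z|^3}\,.
$$

In each pair of particles, call $w$ the one closer to the origin and $z$ the
other. The pairs with $|w|\ge r$ contribute nothing to $\sB_x$. If $|w|<1$, then
$|h|^2\le C\jb z^{-4}$, so these pairs contribute $O(S^2)$ by part (i). If
$1\le|w|<r$, we apply part (ii) with $p=|w|$ and $p'=\infty$ to a constant
multiple of $|w|^2\Re h(\cdot,w)^2$, as \eqref{hb} allows. It replaces the sum
over $z$ by the integral against $\sigma$, with an error $O(S|w|^{-9/4})$. By
part (i), these errors add up to $O(S^2)$. Thus
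\begin{equation}\label{BI}
\sB_x=\sum_{1\le|z_j|<r}I(z_j)+O(S^2)\,,
\end{equation}
where
\begin{equation}\label{defI}
I(w)=\Re\big(\alpha(|w|)\,\psi(w)^2\big)+\int_{|z|>|w|}J(z,w)\,d\sigma(z)
+\nabla^2Q(w)\big(\psi(w),\psi(w)\big)\,.
\end{equation}
Each of the three terms is $O(|w|^{-2})$, which proves the bound on $\sB_x$ for
a bulk disc.

Suppose now that the disc is smooth, and let $2<|w|<r$. Since
$\sigma(z)-\sigma(0)=O(|z|/R)$, we have $\alpha(|w|)=\alpha(1)+O(|w|/R)$. Also,
$$
\nabla^2Q(\psi,\psi)=\pi\sigma\,|\psi|^2+2\Re\big(\psi^2\,\partial_z^2Q\big)\,.
$$
So the first and third terms in \eqref{defI} add up to
$$
\frac{\pi\sigma(0)}{|w|^2}+\Re\frac{\alpha'}{\bar w^2}+
O\left(\frac1{R|w|}\right)\,,
$$
where $\alpha'=\alpha(1)+2\partial_z^2Q(0)$ is bounded and independent of $w$.

For the second term, let $J_0$ be defined like $J$, with $1/\bar z$ in place of
$\psi$. It obeys the same bound as $J$ and coincides with $J$ for $|z|\le r/2$.
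Hence, for almost all $|z|>|w|$,
$$
\big|\sigma(z)J(z,w)-\sigma(0)J_0(z,w)\big|\le
C\left(\frac{|z|}R\right)^{1/2}\frac1{|w|\,|z|^3}\,.
$$
Explicitly,
$$
J_0(z,w)=\Re\left[\frac1{z^2\bar w^2}
\left(\frac{(1-\bar w/\bar z)^2}{(1-w/z)^2}-1\right)\right]\,.
$$
Expand in powers of $w/z$ and $\bar w/\bar z$ and average over $\arg z$. Only
the term $\bar w^2/\bar z^2$ survives, and it gives $|z|^{-4}$. Therefore
$\int_{|z|>|w|}J_0\,d^2z=\pi/|w|^2$. Altogether,
$$
I(w)=\frac{2\pi\sigma(0)}{|w|^2}+\Re\frac{\alpha'}{\bar w^2}+
O\left(R^{-1/2}|w|^{-3/2}\right)\,.
$$
Insert this in \eqref{BI}. By part (i), the remainders and the terms with
$|z_j|\le2$ add up to $O(S)$. The main terms are evaluated in \eqref{sums}.
\end{proof}

\subsubsection{}

Define $\sA_y$ and $\sB_y$ in the same way, with the origin at $y$. From now on,
let $S$ be the larger of the two random variables that Proposition \ref{plocal}
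attaches to the centers $x$ and $y$. We choose
$$
v=v^y-v^x\,,\qquad v^x(z)=\frac{\psi(z-x)}{2\pi\sigma(x)}\,,\qquad
v^y(z)=\frac{\psi(z-y)}{2\pi\sigma(y)}\,.
$$
The discs $D(x,r)$ and $D(y,r)$ are at distance at least $R/2$. By part (i) of
Proposition \ref{plocal}, the sums $\sum|v^x(z_i)|$ and $\sum|v^y(z_i)|$ are
$O(SR)$. Hence
$$
\partial_v\Lambda=\beta\left(\frac{\sA_x}{2\pi\sigma(x)}+
\frac{\sA_y}{2\pi\sigma(y)}\right)+O(S)\,.
$$
In the first sum in \eqref{hess}, the terms that mix $v^x$ and $v^y$ are
bounded by
$$
2\beta\sum_{i\ne j}\frac{|v^x(z_i)|\,|v^y(z_j)|}{|z_i-z_j|^2}=O(S^2)\,.
$$
The second line of \eqref{hess} is bounded by
$C\sum\big(\jb{z_i-x}^{-4}+\jb{z_i-y}^{-4}\big)=O(S)$. Hence
$$
-\theta''=\beta\left(\frac{\sB_x}{(2\pi\sigma(x))^2}+
\frac{\sB_y}{(2\pi\sigma(y))^2}\right)+O(S^2)\,.
$$

Since $\E_tS^2\le C$, Lemma \ref{lAB} shows that for smooth discs both
$\E_t\,\partial_v\Lambda$ and $\E_t(-\theta'')$ are equal to
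$2\beta\log R+O(1)$. Then \eqref{CR} gives, uniformly in $t$,
$$
\Var_t\Lambda\ge2\beta\log R-C\,.
$$
For bulk discs it gives $\Var_t\Lambda\ge c\log R-C$. In view of \eqref{conv},
Theorem \ref{t4} follows.

\subsection{Clustering and mixing}\label{sfinal}

\subsubsection{}

Let again $0<\beta\le4$. For $k\le N$, the function
\begin{equation}\label{psh}
\log\rho(u_1,\dots,u_k)-\beta\sum_{i<j}\log|u_i-u_j|+\beta\sum_iQ(u_i)
\end{equation}
is the logarithm of an integral of $\prod_{i,j}|u_i-z_j|^\beta$ against a
positive measure. Integrals of logarithmically subharmonic functions are
logarithmically subharmonic, so \eqref{psh} is subharmonic in each $u_i$.

For $k=1$, it follows from (A) that $\rho(z)\,e^{\beta\kappa|z-u|^2/4}$ is
subharmonic in $z$. If $u$ is the center of a bulk disc of radius $R_0$, then
Proposition \ref{plocal}, with $\omega=0$, gives
\begin{equation}\label{dens}
\rho(u)\le C\int_{D(u,1)}\rho=C\,\E\,\mu(D(u,1))\le C\,.
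\end{equation}
Theorem \ref{t1} now follows from Theorems \ref{t3} and \ref{t4} and from
\eqref{dens}.

\subsubsection{}

To deduce Theorem \ref{t2}, we have to compensate for the factor $e^{Ck^2}$ in
\eqref{main}. We use averaging over circles, as in \cite{Th}. Let
$X\subset D(x,a)$ and $Y\subset D(y,a)$ be disjoint sets, either of which may be
empty, with $k\le N$ points $u_1,\dots,u_k$ in total. Let $L\ge2a$ and assume
$R\ge a+L+R_0$.

The value of \eqref{psh} is at most its average over independent uniform points
$w_i$ on the circles $|w_i-u_i|=L$. On these circles,
$\log\rho(w_1,\dots,w_k)\le k^2+Ck$ by \eqref{upper} and \eqref{dens}. The
average of $Q(w_i)$ is at most $Q(u_i)+\kappa L^2/4$. The average of
$\log|w_i-w_j|$ is at least $\log\max(L,|u_i-u_j|)$. Finally, at least
$k^2/4-k/2$ of the pairs satisfy $|u_i-u_j|\le2a$. Thus
$$
\log\rho(X\cup Y)\le k^2+Ck+\frac{\beta\kappa L^2}4\,k
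-\beta\left(\frac{k^2}4-\frac k2\right)\log\frac L{2a}\,.
$$
The same estimate applies to $X$ and to $Y$ separately. Given $A>0$, we choose
$L$ large and conclude that, for all sufficiently large $R$ and all $k$,
\begin{equation}\label{crowd}
\rho(X\cup Y)+\rho(X)\,\rho(Y)\le C(\beta,\kappa,a,A)\,e^{-Ak^2}\,.
\end{equation}

We may assume $\delta<\beta/4$. For large $R$, Theorem \ref{t1} applies to $X$
and $Y$ with $R/2$ in place of $R$. Take the geometric mean of the bounds
\eqref{main} and \eqref{crowd}, with weights $1-4\delta/\beta$ and
$4\delta/\beta$, and choose $A$ so large that the dependence on $k$ disappears.
We obtain
\begin{equation}\label{unif}
\big|\rho(X\cup Y)-\rho(X)\,\rho(Y)\big|\le
C(\beta,\kappa,a,\delta)\,R^{-\beta/4+\delta}\,,
\end{equation}
uniformly in $k$.

By M\"obius inversion, we can write $F(\xi)=\sum_{X\subset\xi}f(X)$ for finite
configurations $\xi\subset D(x,a)$, with $|f(X)|\le2^{|X|}\|F\|_\infty$. In the
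same way, $G(\xi)=\sum_{Y\subset\xi}g(Y)$. The two discs being disjoint,
$$
\Cov(F,G)=\sum_{n,m\ge1}\frac1{n!\,m!}\int_{D(x,a)^n}\int_{D(y,a)^m}
f(X)\,g(Y)\big[\rho(X\cup Y)-\rho(X)\rho(Y)\big]\,dY\,dX\,.
$$
Now \eqref{unif} implies \eqref{mix} for large $R$. For bounded $R$ it is
trivial. The proof for bulk discs is the same, with $\eta$ in place of
$\beta/4$. This proves Theorem \ref{t2}.

\subsubsection{}\label{slim}

Finally, let $N\to\infty$ with $\kappa$ fixed, and look at the gas from the
center of a smooth disc whose radius tends to infinity. By \eqref{dens}, the
resulting point processes are tight in the vague topology. The estimate
\eqref{mix}, with $R=|x-y|$, passes to any limit point when $F$ and $G$ are
continuous. It then holds for all bounded measurable $F$ and $G$, by
approximation in $L^1$.

For the gas on the sphere, every isometry of the plane is a locally uniform
limit of isometries of the growing spheres. So each limit point is invariant
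under all Euclidean isometries. By \eqref{mix} it is mixing, and in particular
ergodic, under translations. Thus for $0<\beta\le4$ it is not a nontrivial
mixture of stationary states, as an isotropic state with orientational order
would have to be.

\end{document}
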